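\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\def\R{{\mathbb R}}
\def\mG{{\mathcal G}}
\def\mM{{\mathcal M}}
\def\mN{{\mathcal N}}
\def\mZ{{\mathcal Z}}
\def\mD{{\mathcal D}}
\def\mC{{\mathcal C}}
\def\mO{{\mathcal O}}
\def\sq{{\mathsf q}}
\def\sh{{\mathsf h}}
\def\spp{{\mathsf p}}
\def\les{\lesssim}
\def\la{\langle}
\def\ra{\rangle}
\def\eps{\epsilon}
\def\1{{\bf 1}}
\def\odd{{\rm odd}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Derivative NLS on the half line in $L^2$]{The derivative nonlinear Schr\"odinger equation on the half line at critical regularity}
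\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Dirichlet problem for the derivative nonlinear Schr\"odinger equation on the half line is locally wellposed for initial data in $H^s$ and boundary data in $H^{\frac{2s+1}4}$, of arbitrary size, for all $0\le s\le\frac12$. The previously known range began at $s>\frac12$. The exponent $s=0$ is scaling critical and cannot be lowered. For $s<\frac12$ the solutions are global if the data are small in the critical norms, or if the boundary data vanish and the mass is below the sharp constant $2\pi$. The main ingredient is a Lipschitz estimate for the Dirichlet to Neumann map at critical regularity, which we derive from the analyticity of the Weyl function.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the derivative nonlinear Schr\"odinger (DNLS) equation on the half line,
\begin{equation}\label{DNLS}
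\left\{\begin{array}{l}
iq_t+q_{xx}-i(|q|^2q)_x=0,\qquad x,t\in\R^+,\\
q(x,0)=G(x),\qquad q(0,t)=H(t).
\end{array}\right.
\end{equation}
The equation is a model for Alfv\'en waves and is completely integrable \cite{KN}. The natural data are $G\in H^s(\R^+)$ and $H\in H^{\frac{2s+1}4}(\R^+)$, and the problem is scaling critical at $s=0$.

On the real line, Takaoka \cite{Ta} proved local wellposedness for $s\ge\frac12$. Below this exponent the flow is not uniformly continuous \cite{BL}, so contraction arguments are unavailable. Large data were shown to be global for $s\geq\frac12$ by Bahouri and Perelman \cite{BP}. The method of commuting flows then gave wellposedness in $H^{1/6}$ for mass below $4\pi$ \cite{KNV}, and finally in $L^2(\R)$, by Harrop-Griffiths, Killip, Ntekoume and Vi\c san \cite{HKNV}.

On the half line, smooth solutions were analyzed by Lenells \cite{L1,L2} with the method of Fokas \cite{F}. The best wellposedness result known to us is due to Erdo\u gan, G\"urel and Tzirakis \cite{EGT}. They consider $u=\mG_\alpha q$, where $\mG_\alpha f(x)=f(x)\exp(-i\alpha\int_x^\infty|f|^2)$ and $\alpha\in\R$, and the problem
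\begin{equation}\label{gauged}
\left\{\begin{array}{l}
iu_t+u_{xx}-i(2\alpha+1)u^2\bar u_x-i(2\alpha+2)|u|^2u_x+\frac\alpha2(2\alpha+1)|u|^4u=0,\\
u(x,0)=g(x),\qquad u(0,t)=h(t),
\end{array}\right.
\end{equation}
which is \eqref{DNLS} when $\alpha=0$. They prove local wellposedness for $s\in(\frac12,\frac52)$, $s\ne\frac32$, and global wellposedness for data that are small in $H^1\times H^1$. Their argument is a contraction, and the commuting flows of \cite{HKNV} do not respect a boundary condition. Here we treat the whole range $0\le s\le\frac12$.

We work in the classes of \cite{EGT},
\[
\mZ^s_T=C\big([0,T];H^s_x(\R^+)\big)\cap C_b\big([0,\infty);H_t^{\frac{2s+1}4}(0,T)\big).
\]
For $s<\frac12$ the data space is $\mD^s=H^s(\R^+)\times H^{\frac{2s+1}4}(\R^+)$. For $s=\frac12$ we impose the usual integral compatibility condition, cf.\ \cite{Au}, by adding $(\int_0^1|G(x)-H(x^2)|^2\frac{dx}x)^{1/2}$ to the norm.

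\begin{definition}\label{def}
A solution of \eqref{DNLS} on $[0,T]$ is a function $q\in\mZ^0_T$ which takes the given data and satisfies the equation in distributions. A solution of \eqref{gauged} is a function $u=\mG_\alpha q$ which takes the data $(g,h)$, where $q\in\mZ^0_T$ satisfies the DNLS equation. The problem is locally wellposed in $H^s(\R^+)$ if\\
i) every point of $\mD^s$ has a neighborhood whose elements have solutions in $\mZ^s_T$, for a common $T>0$,\\
ii) the solution depends continuously on the data in these spaces,\\
iii) two solutions with the same data coincide.
\end{definition}

Since $H^{1/4}\subset L^4$, the cubic term in \eqref{DNLS} is well defined on $\mZ^0_T$. The nonlinearity of \eqref{gauged} need not be, which is why we read that equation through the gauge, as is done in \cite{HKNV}. Note that iii) refers to all solutions in $\mZ^0_T$, and not only to limits of smooth ones.

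\begin{theorem}\label{thm:local}
Fix $s\in[0,\frac12]$ and $\alpha\in\R$. Then \eqref{gauged}, and in particular \eqref{DNLS}, is locally wellposed in $H^s(\R^+)$. For $s>0$ the time of existence can be chosen in terms of the norm of the data.
\end{theorem}

Together with \cite{EGT}, this covers every $s\in[0,\frac52)$ other than $\frac32$. Our second result replaces the smallness of the energy norms in \cite{EGT} by smallness of the critical norms, and finds the sharp constant when $H=0$.

\begin{theorem}\label{thm:global}
Fix $s\in[0,\frac12)$, $G\in H^s(\R^+)$ and $H\in H^{\frac{2s+1}4}_{loc}([0,\infty))$. The solution of \eqref{DNLS} belongs to $\mZ^s_T$ for every $T>0$ in each of the following cases:\\
i) $\|G\|_{L^2}+\|H\|_{\dot H^{1/4}}$ is smaller than an absolute constant,\\
ii) $H=0$ and $\|G\|_{L^2}^2<2\pi$.\\
In either case, if $G\in H^1$, $H\in H^1_{loc}$ and $G(0)=H(0)$, then $q\in\mZ^1_T$ for every $T$.
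\end{theorem}

\begin{rmk}\label{rmk:sharp}\rm
Both thresholds are sharp. Wu \cite[Theorem 1.2]{Wu} proved that for $H=0$, data $G\in C_c^\infty(\R^+)$ with negative energy blow up in $H^1$ in finite time. Such data exist at every mass above $2\pi$. By Lemma~\ref{lem:H1}, these solutions cannot be continued in $\mZ^0_T$ either. The data $\lambda^{1/2}G(\lambda x)$ have constant mass, tend to zero in $H^s$ for every $s<0$ as $\lambda\to\infty$, and have lifespans $O(\lambda^{-2})$. Thus part i) of Definition~\ref{def} fails at the origin for $s<0$, even for smooth data, and for $s=0$ the existence time cannot depend on the norm alone. We do not treat mass exactly $2\pi$, or the exponents $s=\frac32$ and $s\ge\frac52$.
\end{rmk}

The proof has two parts. The a priori estimates come from the conservation law for the logarithm of the transmission coefficient. On the line this method goes back to \cite{KVZ}, and it was developed for DNLS in \cite{KS,TX,KNV,HKNV}. We apply it on $(x,\infty)$, and choose two spectral parameters so that the flux through the endpoint is coercive.

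The second part is uniqueness. The Weyl function of the spatial Lax operator obeys a Riccati equation in time whose coefficients are the Dirichlet and Neumann values. This is a form of the global relation \cite{F,L1}; see also \cite{Sa} for uniqueness theorems based on the evolution of Weyl functions. Our new observation is that two solutions with the same initial data produce three analytic functions of the spectral parameter, whose domains cover the plane and which nearly agree on the overlaps. The overlaps stay away from the spectrum at high frequency, so all estimates there are perturbative, even at $s=0$. The Cauchy formula then bounds the difference of the Neumann values by that of the Dirichlet values.

In Section~\ref{sec:notion} we construct the Neumann trace and the Weyl function of a rough solution. Section~\ref{sec:apriori} contains the a priori estimates. Theorem~\ref{thm:local} is proved in Section~\ref{sec:local}, and Theorem~\ref{thm:global} in Section~\ref{sec:global}. The Appendix contains a lemma on multipliers.

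\subsection{Notation}
We write $\hat f(\xi)=\int e^{-ix\xi}f(x)dx$, and $\tau$ is the variable dual to $t$. Functions on $\R^+$ or on $[0,T]$ are extended by zero, which is a bounded operation on $H^r$ for $|r|<\frac12$. The odd extension is denoted by $f_\odd$. The indices $N,N'$ range over $1,2,4,\dots$. Given $s\in[0,\frac12)$ we fix
\[
\max(s,\tfrac14)<\rho<\sigma<\tfrac12,\qquad a=\tfrac14+\tfrac\sigma2,\qquad \nu=\tfrac12-\sigma .
\]
The number $\eps$ is always sufficiently small in terms of these, and implicit constants do not depend on it. We use the dilation invariant norm
\[
\|f\|_\mM=\|f\|_{L^\infty}+\sup_{y>0}y^{-1/2}\|f(\cdot+y)-f\|_{L^2}
\]
and, for $0\le r<\frac12$, the spaces
\[
A^r=\dot H^r\cap\mM,\qquad \mN^r=\dot H^r+\dot H^{-r},\qquad Y^r=L^2+\dot H^r,\qquad Y=Y^\nu .
\]
The Fourier weights of $\mN^r$ and $Y^r$ are $\min(|\xi|,|\xi|^{-1})^r$ and $\min(|\xi|,1)^r$. For $\Re z\neq0$ let $K_z=(\partial+z)^{-1}$. Its kernel is supported on the positive axis if $\Re z>0$, and on the negative axis if $\Re z<0$. Lemma~\ref{lem:mult} lists the properties of these objects, and we use it without further comment. In particular, multiplication by the indicator of an interval is uniformly bounded on all of these spaces.

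\section{Notion of a solution}\label{sec:notion}

Put $Q=|q|^2q$ and $p=iq_x+Q$, so that the equation reads $q_t=p_x$. It is invariant under
\[
q^N(x,t)=N^{-1/2}q(x/N,t/N^2),\qquad p^N(x,t)=N^{-3/2}p(x/N,t/N^2).
\]
This scaling preserves the norms of $q$ in $L^2_x$ and $\dot H^{1/4}_t$, and of $p$ in $\dot H^{-1/4}_t$. Moreover $\|G^N\|_Y\les\|G\|_Y$, and $\|G^N\|_Y\to0$ as $N\to\infty$, uniformly on compact subsets of $L^2$. By Sobolev embedding, $\sup_y\|G\|_{L^2(y,y+1)}\les\|G\|_Y$. For a solution on $[0,T]$ we set
\[
\eta=\sup_{t\le T}\|q(\cdot,t)\|_Y,\qquad B(x)=\|q(x,\cdot)\|_{\dot H^{1/4}},\qquad B_\infty=\sup_{x\geq0}B(x).
\]

\subsection{The Neumann trace}
Taking the Fourier transform in time gives
\begin{equation}\label{ft}
\hat p=i\hat q_x+\hat Q,\qquad \hat p_x=i\tau\hat q+\beta,\qquad \beta(x,\tau)=e^{-i\tau T}q(x,T)-G(x).
\end{equation}
Hence $\hat p(\cdot,\tau)$ is continuous on $[0,\infty)$, and two integrations by parts show that
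\begin{equation}\label{ptrace}
\hat p(x,\tau)=-iN\hat q(x,\tau)+\int_0^\infty e^{-Ny}\big[i(N^2-\tau)\hat q+N\hat Q-\beta\big](x+y,\tau)\,dy .
\end{equation}
Let $I_1=[-1,1]$ and $I_N=\{N^2/4<|\tau|\le N^2\}$ for $N\geq2$, and define
\[
\sh_N(x)=N^{1/2}\|\hat q(x,\cdot)\|_{L^2(I_N)},\qquad \spp_N(x)=N^{-1/2}\|\hat p(x,\cdot)\|_{L^2(I_N)} .
\]
Since $L^{4/3}\subset\dot H^{-1/4}$, formula \eqref{ptrace} gives, for $T\le1$,
\begin{equation}\label{pbound}
\spp_N(x)\les\eta+B(x)+\int_0^\infty e^{-y}(B+B^3)(x+y/N)\,dy .
\end{equation}
As $a>\frac14$, it follows that $p\in C_b([0,\infty);H^{-a}_t)$. The traces $q(x,\cdot)$ and $p(x,\cdot)$ are supported in $[0,T]$. So for $T\le1$ their homogeneous and inhomogeneous norms of order $\pm\frac14$ are equivalent.

\subsection{The Weyl function}
We use the Lax pair of \cite{KN} in the form
\[
U=\begin{pmatrix}-ik&q\\k\bar q&ik\end{pmatrix},\qquad
V=\begin{pmatrix}-2ik^2-ik|q|^2&2kq+p\\c&2ik^2+ik|q|^2\end{pmatrix},\qquad c=2k^2\bar q+k\bar p .
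\]
Let $\Sigma$, $\Sigma_+$ and $\Sigma_-$ be the sets of $|k|\ge\frac12$ with $\arg k$ in $[\frac\pi8,\frac{7\pi}8]$, $[\frac\pi8,\frac{3\pi}8]$ and $[\frac{5\pi}8,\frac{7\pi}8]$, respectively. The Weyl function $m$ and the logarithmic transmission coefficient $\Lambda$ are defined by
\begin{equation}\label{ricx}
m_x=-2ikm+q-k\bar qm^2,\qquad \Lambda(x)=-k\int_x^\infty\bar qm\,dy .
\end{equation}
Under the scaling above, $k$ becomes $k/N$ and $m$ becomes $N^{1/2}m$.

\begin{lemma}\label{lem:weyl}
Let $q\in L^2(\R^+)$ with $\|q\|_Y\le\eps$, and let $k\in\Sigma$. Then \eqref{ricx} has a unique solution $m\in H^1(\R)$ with $|k|^{1/2}\|m\|_{L^\infty}\les\eps$. It is analytic in $k$ and continuous in $q\in L^2$, and
\[
|k|\|m\|_{L^2}\les\|q\|_{L^2},\qquad |k|^{1/2}|m(x)|\les\|q\|_{L^2(x,\infty)} .
\]
If $|k|\le2$ and $z=\|q\|_{\mN^\sigma}$, then $|m(x)|\les z\les\eps$ and
\begin{equation}\label{expand}
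m(x)=-\int_x^\infty e^{2ik(y-x)}q\,dy+O(\eps^2z),\qquad
\Lambda(x)=\frac{ik}{2\pi}\int\frac{|\widehat{\1_{(x,\infty)}q}|^2}{\xi+2k}\,d\xi+O(\eps^2z^2).
\end{equation}
\end{lemma}

\begin{proof}
By scaling we may take $|k|\le2$. The equation is $m=K(q-k\bar qm^2)$, where $K=K_{2ik}$ is given by $Kf(x)=-\int_x^\infty e^{2ik(y-x)}f\,dy$. This is a contraction on small balls of $L^\infty$ and of $\mM$, and it gives $\|m\|_{A^r}\les\|q\|_{\mN^r}\les\eps$ for $r=\sigma,\nu$. The $L^2$ bounds follow from Young's inequality.

Only the expansion of $\Lambda$ needs comment. Replace $q$ by $\1_{(x,\infty)}q$, which does not change $m$ on $(x,\infty)$. The remainder is then $k^2\int\bar q\mu m^2$, where $\mu=K^t\bar q$ and $K^t$ is the transpose. We have $\|\mu m^2\|_{\dot H^\sigma}\les z\eps^2$ and, by Sobolev embedding,
\[
\|\mu m^2\|_{\dot H^{-\sigma}}\les\|\mu\|_{L^{1/\nu}}\|m\|_{L^{1/\sigma}}^2\les\|\mu\|_{\dot H^\sigma}\|m\|^2_{\dot H^\nu}\les z\eps^2 .
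\]
Pairing with $\bar q\in\mN^\sigma$ finishes the proof.
\end{proof}

We call a solution \emph{admissible} if $\eta\le\eps$ and, for all $x\ge0$ and $k\in\Sigma$, we have $m(x,\cdot)\in H^{1-a}(0,T)$ and
\begin{align}
m_t&=-4ik^2m+2kq+p-\mC,\qquad \mC:=2ik|q|^2m+cm^2,\label{rict}\\
\Lambda_t&=ik|q|^2+cm .\label{flux}
\end{align}
The space $H^{1-a}(0,T)$ is an algebra which acts on $H^{-a}(0,T)$. So these products make sense, and the rules of calculus hold by density.

\begin{lemma}\label{lem:lax}
A solution is admissible if $\eta$ is sufficiently small in terms of $B_\infty$.
\end{lemma}

\begin{proof}
By scaling and subdivision we may assume $|k|\le2$ and $T\le1$. Fix $\varphi\in C_c^\infty(0,1)$ of integral one and put $q_n(x,t)=\int\varphi(y)q(x+y/n,t)dy$. Define $p_n$ and $Q_n$ in the same way. Then $\partial_tq_n=\partial_xp_n$ and $p_n=i\partial_xq_n+|q_n|^2q_n+e$, where $e=Q_n-|q_n|^2q_n$. Form $U,V,m$ from $(q_n,p_n)$ and drop the index. A computation gives
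\[
\Omega:=U_t-V_x+[U,V]=k\begin{pmatrix}q\bar e-\bar qe&-2ie\\2ik\bar e&\bar qe-q\bar e\end{pmatrix}.
\]
The original solution lies in $C_b([0,\infty);L^4_t)$. Hence $\|\Omega(x,\cdot)\|_{L^1_t}$ is uniformly bounded, and tends to zero for each $x$ as $n\to\infty$.

The difference of $m$ at two times solves a linear equation in $x$, whose propagator from $y>x$ to $x$ is $O(e^{-(y-x)/4})$. Therefore $m_t\in L^\infty_xL^1_t$ for each $n$. Let $w$ be the left side of \eqref{rict} minus the right side. Then
\begin{gather}
w_x=-2k(i+\bar qm)w+\Omega_{12}+2\Omega_{11}m-\Omega_{21}m^2,\notag\\
\partial_t(k\bar qm)-\partial_x(ik|q|^2+cm)=k\bar qw-\Omega_{11}+\Omega_{21}m .\label{micro}
\end{gather}
The first equation gives $|w(x,t)|\les\int_x^\infty e^{-(y-x)/4}|\Omega(y,t)|dy$. Thus $w\to0$ in $L^1_tL^\infty_x(0,L)$ for every $L$, and the right side of \eqref{micro} tends to zero in $L^1((0,L)\times(0,T))$.

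Integrating the equation for $m$ in time and using \eqref{pbound}, we get
\[
\|m_n(x,\cdot)\|_\mM\le C(B_\infty)\big(1+\|m_n\|_{L^\infty}\|m_n(x,\cdot)\|_\mM\big).
\]
For small $\eta$ this bounds $m_n(x,\cdot)$ in $\mM$, uniformly in $n$ and $x$. Since $m_n\to m$ uniformly, $m_n$ and $m_n^2$ converge in $H^a_t$. Also $p_n(x,\cdot)\to p(x,\cdot)$ in $H^{-a}$. We may therefore pass to the limit, and obtain \eqref{rict} and $m(x,\cdot)\in H^{1-a}(0,T)$.

In the same way, \eqref{micro} shows that $\Lambda(x,t)-\Lambda(x,0)-\int_0^t(ik|q|^2+cm)$ does not depend on $x$. As $x\to\infty$, $\Lambda$ and $m$ tend to zero uniformly in $t$, so $m\to0$ in $H^a_t$. Finally, $\|q(x,\cdot)\|_{L^2_t}\to0$ along a sequence. This proves \eqref{flux}.
\end{proof}

\subsection{Regular solutions}
Let $G\in H^1(\R^+)$ and $H\in H^1_{loc}$ with $G(0)=H(0)$. By \cite[Theorem 1.2]{EGT}, there is a solution in $\mZ^1_T$, with $T$ depending on $\|G\|_{H^1}$ and $\|H\|_{H^{3/4}}$. We call such solutions \emph{regular}. For them $\sup_x\|\1_Iq(x,\cdot)\|_{\dot H^{1/4}}\to0$ as $|I|\to0$. Hence $B_\infty$ is continuous in $T$, and Lemma~\ref{lem:lax}, applied on short intervals, shows that they are admissible whenever $\eta\le\eps$.

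The local conservation laws for mass, momentum and energy are
\begin{gather*}
\partial_t|q|^2=j_x,\qquad j=2\Re(\bar qp)-\tfrac12|q|^4,\\
\partial_t\big(\tfrac12|q|^4-\Im(\bar qq_x)\big)=\partial_x\big(|p|^2-\Im(\bar qq_t)\big),\\
\partial_t\big(|q_x|^2-\tfrac32|q|^2\Im(\bar qq_x)+\tfrac12|q|^6\big)=\partial_x\big(2\Re(\bar q_xq_t)-\tfrac32|q|^2\Im(\bar qq_t)+\tfrac12j^2\big).
\end{gather*}
Their integrated forms hold for regular solutions, by approximation with $H^2$ solutions as in \cite[Section 5]{EGT}. In particular,
\begin{equation}\label{mass}
\Theta(x,t):=\int_x^\infty|q(y,t)|^2dy=\Theta(x,0)-\int_0^tj(x,t')\,dt' .
\end{equation}

\begin{lemma}\label{lem:H1}
A regular solution on $[0,T)$ with bounded mass and $\eta\le\eps$ extends as a regular solution beyond $T$. Consequently, a solution in $\mZ^0_T$ that is regular on $[0,T)$ is regular on $[0,T]$.
\end{lemma}

\begin{proof}
Let $X=\sup_{t\le T'}\|q_x\|_{L^2}$, where $T'<T$. Constants may depend on the mass and on the data. The momentum law gives $\|p(0,\cdot)\|^2_{L^2(0,T')}\le C(1+X)$. The term $j^2$ in the energy law has a favorable sign, so the energy is at most $C(1+X^{1/2})$. Summing the Gagliardo--Nirenberg inequality over unit intervals gives $\|q\|_{L^6}^6\les\eps^4\|q\|_{H^1}^2$, so the energy is at least $\frac12\|q_x\|_{L^2}^2-C$. Hence $X\le C$. For the last statement, rescale so that $\eta\le\eps$.
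\end{proof}

\section{A priori estimates}\label{sec:apriori}

\subsection{Estimates at unit frequency}\label{sec:unit}
Let $q$ be admissible on $[0,T]$, with $T$ arbitrary, and fix $x\ge0$. In this subsection $h=q(x,\cdot)$, $p$ and $m$ are functions of time. We assume that
\begin{equation}\label{small}
\eta+\|h\|_{\dot H^{1/4}}+\|p\|_{H^{-a}}\le\eps,
\end{equation}
and we put
\[
z=\|G\|_{\mN^\sigma}+\|q(\cdot,T)\|_{\mN^\sigma},\qquad \gamma=z+\|h\|_{Y^a}+\|p\|_{H^{-a}}\les\eps .
\]
Split $h=h_<+h_>$ at $|\tau|=1$. Then $\|h_<\|_{A^a}+\|\partial_th_<\|_{L^2}+\|h_>\|_{L^2}\les\gamma$, and both pieces are $O(\eps)$ in $\dot H^{1/4}\subset L^4$. For $k\in\Sigma_\pm$, equation \eqref{rict} reads
\begin{equation}\label{mK}
m=K\big(2kh+p-\mC+m(0)\delta_0-m(T)\delta_T\big),\qquad K=K_{4ik^2}.
\end{equation}

\begin{lemma}\label{lem:m}
For $k\in\Sigma_\pm$ with $|k|\le2$ we have $\|m-\frac{h_<}{2ik}\|_{A^0}\les\gamma$ and $\|\mC\|_{H^{-a}}\les\eps^2\gamma$. In particular, $\|m\|_{A^a}\les\gamma$ and $\|m\|_{A^{1/4}}\les\eps$.
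\end{lemma}

\begin{proof}
Let $r=m-h_</(2ik)$. It satisfies \eqref{mK} with $2kh$ replaced by $2kh_>-\partial_th_</(2ik)$. Hence $\|r\|_{A^0}\les\gamma+\|\mC\|_{H^{-a}}$. We know that $\|m\|_{L^\infty}\les\eps$, $\|m\|_\mM\les\gamma+\|r\|_{A^0}$ and $\|m\|_{L^4}\les\eps+\|r\|_{A^0}$. Therefore
\[
\|\mC\|_{H^{-a}}\les\big(\|h\|_{L^4}^2+\|h\|_{L^4}\|m\|_{L^4}+\|p\|_{H^{-a}}\|m\|_\mM\big)\|m\|_{L^\infty}\les\eps^2(\gamma+\|r\|_{A^0}).
\]
Since $\|r\|_{A^0}$ is finite, the last term can be absorbed.
\end{proof}

\begin{lemma}\label{lem:two}
We have
\begin{equation}\label{oddlaw}
\Big|\int\frac{|\hat p|^2-\tau|\hat h|^2}{\tau^2+16}\,d\tau\Big|\les z\gamma+\eps^2\gamma^2 .
\end{equation}
If $x=0$ and $d=\|G\|_{\mN^\sigma}+\|h\|_{Y^a}$, then also
\begin{equation}\label{evenlaw}
\int\frac{\xi^2}{\xi^4+16}\,|\widehat{q_\odd}(\xi,T)|^2d\xi\les d\gamma+\eps^2\gamma^2 .
\end{equation}
\end{lemma}

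\begin{proof}
Let $k\in\Sigma_\pm$ with $|k|=1$, and let $\mu=K^tc$. Inserting \eqref{mK} in \eqref{flux} gives
\[
[\Lambda]_0^T=ik\|h\|_{L^2}^2+\int cK(2kh+p)-[m\mu]_0^T-\int\mu\,\mC .
\]
As in Lemma~\ref{lem:m}, $\|\mu+\frac i2\bar h_<\|_{A^0}\les\gamma$. So $-\int\mu\mC=\frac i2\int\bar h_<\mC+O(\eps^2\gamma^2)$. The part of $\mC$ that contains $\bar p$ contributes at most $\|p\|_{H^{-a}}\|\bar h_<m^2\|_{A^0}\les\eps^2\gamma^2$. The rest of $\mC$ is $2ik|h|^2m+2k^2\bar hm^2$. In it we replace $h$ by $h_<$ and $m$ by $h_</(2ik)$, one factor at a time, and arrive at $\frac12|h_<|^2h_<$. Each replacement costs $O(\eps^2\gamma^2)$: put the difference in $L^2$, the outer factor $\bar h_<$ in $L^\infty$, and the other two factors in $L^4$. By Plancherel's identity we conclude that
\begin{equation}\label{fluxexp}
[\Lambda]_0^T=-\frac{ik}{2\pi}\int\frac{|\hat p|^2-\tau|\hat h|^2+4k\Re(\overline{\hat h}\hat p)}{\tau+4k^2}\,d\tau+\frac i4\|h_<\|_{L^4}^4-[m\mu]_0^T+O(\eps^2\gamma^2).
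\end{equation}

We use this at $k_+=e^{i\pi/4}$ and $k_-=-\bar k_+$, indicated by subscripts. In $\Lambda_++\bar\Lambda_-$ the quartic terms and the cross terms cancel:
\[
[\Lambda_++\bar\Lambda_-]_0^T=-\frac{ik_+}\pi\int\frac{|\hat p|^2-\tau|\hat h|^2}{\tau+4i}\,d\tau+O(z\gamma+\eps^2\gamma^2).
\]
By \eqref{expand} the left side is $O(z^2)$, because its quadratic part has the symbol $\frac{ik_+}\pi\frac{\xi}{\xi^2-4i}$. Dividing by $k_+$ and taking real parts gives \eqref{oddlaw}.

Now let $x=0$. From \eqref{fluxexp},
\[
\Re[\Lambda_+-\bar\Lambda_-]_0^T=\frac4\pi\int\frac{\tau\Re(\overline{\hat h}\hat p)}{\tau^2+16}\,d\tau-\Re[m_+\mu_+-m_-\mu_-]_0^T+O(\eps^2\gamma^2).
\]
The integral is $O(d\gamma)$. So are all the terms at $t=0$, by \eqref{expand}. The support of the kernel gives $\mu_-(T)=0$. Moreover,
\[
\mu_+=-k_+K_4(2k_+\bar h+\bar p),\qquad m_-(T)=e^{-4T}m_-(0)+K_4(2k_-h+p-\mC_-)(T),
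\]
so $\mu_+(T)=-k_+\overline{m_-(T)}+O(d+\eps^2\gamma)$. Hence
\[
\Re\big(\Lambda_+-\bar\Lambda_--k_+m_+\bar m_-\big)(T)=O(d\gamma+\eps^2\gamma^2).
\]
By \eqref{expand}, the expression in parentheses equals, up to $O(\eps^2\gamma^2)$,
\[
k_+\int_0^\infty\!\!\int_0^\infty\big(e^{2ik_+|x-y|}-e^{2ik_+(x+y)}\big)q(y,T)\bar q(x,T)\,dxdy=\frac1\pi\int\frac{|\widehat{q_\odd}(\xi,T)|^2}{\xi^2-4i}\,d\xi .
\]
Indeed, the kernel on the left is four times the Dirichlet Green's function of $-\partial_x^2-4i$. Taking real parts proves \eqref{evenlaw}.
\end{proof}

\subsection{Summation over frequencies}
Let $\sq_1(t)=\|q(\cdot,t)\|_Y$ and, for $N\ge2$, let $\sq_N(t)=\|\widehat{q_\odd}(\cdot,t)\|_{L^2(N/2<|\xi|\le N)}$. Following \cite{Tao}, we attach to a bounded sequence $y$ its frequency envelope
\[
y_N^*=\sup_{N'}\min(N/N',N'/N)^\rho\,y_{N'} .
\]
Then $y^{**}=y^*$ and $\|N^sy_N^*\|_{\ell^2}\les\|N^sy_N\|_{\ell^2}$, and the same bound holds with $0$ in place of $s$. We have
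\begin{equation}\label{env}
\|q(\cdot,t)^N\|_{\mN^\sigma}\les\sq_N^*(t),\qquad \|q(x,\cdot)^N\|_{Y^a}\les\sh_N^*(x),\qquad \|p(x,\cdot)^N\|_{H^{-a}}\les\spp_N^*(x),
\end{equation}
because in each norm the block $N'$ carries a weight $O(\min(N/N',N'/N)^\sigma)$.

\begin{proposition}\label{prop:apriori}
Let $q$ be admissible on $[0,T]$.\\
i) If $\eta+B(x)+\sup_N\spp_N(x)\le\eps$ for some $x\geq0$, then
\[
\spp^*(x)\les\sh^*(x)+\sq^*(0)+\sq^*(T),\qquad \|p(x,\cdot)\|_{H^{-1/4}}\les\|q(x,\cdot)\|_{H^{1/4}}+\eta .
\]
ii) If $T\le1$ and $\eta+B_\infty\le\eps$, then
\[
\sup_t\sq_N(t)+\sup_x\big(\sh_N(x)+\spp_N(x)\big)\les d_N^*,\qquad d_N:=\sq_N(0)+\sh_N(0)+(\eta+T^{3/4})\1_{N=1}.
\]
\end{proposition}

\begin{proof}
i) Every $q^N$ satisfies \eqref{small}, with $C\eps$ in place of $\eps$. Let $y=\sh(x)+\sq(0)+\sq(T)$. Then \eqref{oddlaw} and \eqref{env} give
\[
\spp_N^2\les y_N^*(y_N^*+\spp_N^*)+\eps^2(y_N^*+\spp_N^*)^2 .
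\]
Thus $\spp_N\le\frac12\spp_N^*+Cy_N^*$. Taking envelopes gives the first claim, and summing squares gives the second.

ii) By \eqref{pbound}, part i) applies at every $x$. Write $\sq_N$, $\sh_N$ for the suprema over $t$ and $x$; these sequences are bounded. Apply \eqref{evenlaw} to the rescaling of $q|_{[0,t]}$, and use i) at $x=0$. For $N\ge2$ we get
\[
\sq_N^2\les d_N^*(d_N^*+\sq_N^*)+\eps^2(d_N^*+\sq_N^*)^2 .
\]
Since $\sq_1=\eta\le d_1$, it follows as before that $\sq^*\les d^*$.

For $x>0$, the form in \eqref{oddlaw} is coercive only on $\tau<0$. For $\tau=\lambda^2>0$, however, \eqref{ft} is the elliptic equation $\hat q_{xx}-\lambda^2\hat q=i\hat Q_x-i\beta$. Its bounded solution satisfies
\[
|\hat q(x,\tau)|\le|\hat H(\tau)|+\frac1{2\lambda}\big|e^{-\lambda|\cdot|}*\beta_\odd\big|(x)+\int_0^\infty e^{-\lambda|x-y|}|\hat Q(y,\tau)|\,dy .
\]
In the notation of Section~\ref{sec:unit}, $\||h|^2h_>\|_{L^1}+\||h|^2h_<\|_{L^2}\les\eps^2\|h\|_{Y^a}$. By scaling, $N^{-1/2}\|\hat Q(y,\cdot)\|_{L^2(I_N)}\les\eps^2\sh_N^*$. Hence, for $N\ge2$,
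\[
N^{1/2}\|\hat q(x,\cdot)\|_{L^2(I_N\cap\R^+)}\les d_N^*+\eps^2\sh_N^* .
\]
For $N=1$ we have $\sh_1\les\sup_x\|q(x,\cdot)\|_{L^1_t}\les T^{3/4}\le d_1$. Now write $|\tau|=-\tau+2\max(\tau,0)$ and use \eqref{oddlaw} for $q^N$, together with i). This gives
\[
\sh_N^2\les d_N^*(d_N^*+\sh_N^*)+\eps^2(d_N^*+\sh_N^*)^2 .
\]
So $\sh^*\les d^*$, and i) then bounds $\spp$.
\end{proof}

\section{Local theory: The proof of Theorem~\ref{thm:local}}\label{sec:local}

We take $\alpha=0$ until Section~\ref{sec:alpha}.

\subsection{Uniqueness of solutions}
We begin with an algebraic fact, which will be used for both $W=V$ and $W=U$. Let $W,\tilde W$ be traceless $2\times2$ matrix functions of one variable. Suppose that $m'=W_{12}-2W_{22}m-W_{21}m^2$, that $\tilde m$ solves the same equation with $\tilde W$, and that $m(0)=\tilde m(0)$. Define
\begin{equation}\label{R}
R'=\tilde WR-RW,\quad R(0)=I,\qquad \phi=\int_0^{\,\cdot}(W_{22}+W_{21}m),\qquad \theta=\tilde\phi-\phi,\qquad S=R_{21}.
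\end{equation}
The change of frame $\left(\begin{smallmatrix}1&m\\0&1\end{smallmatrix}\right)$ turns $W$ into $\left(\begin{smallmatrix}-\phi'&0\\W_{21}&\phi'\end{smallmatrix}\right)$. Therefore
\[
R=\begin{pmatrix}1&\tilde m\\0&1\end{pmatrix}\begin{pmatrix}e^{-\theta}&0\\S&e^\theta\end{pmatrix}\begin{pmatrix}1&-m\\0&1\end{pmatrix},
\]
and
\begin{equation}\label{S}
S'=(\phi+\tilde\phi)'S+\tilde W_{21}e^{-\theta}-W_{21}e^\theta,\qquad R_{12}=\tilde me^\theta-me^{-\theta}-m\tilde mS .
\end{equation}
For $W=U$ and $W=V$, the matrix $\left(\begin{smallmatrix}0&1\\k&0\end{smallmatrix}\right)$ conjugates $\overline{W(\bar k)}$ to $W(k)$. Hence
\begin{equation}\label{sym}
R_{12}(k)=\overline{S(\bar k)}/k .
\end{equation}
We write $\Delta f=\tilde f-f$.

\begin{proposition}\label{prop:lip}
Let $T\le1$, and let $q,\tilde q$ be admissible solutions on $[0,T]$ with the same initial data. Suppose that each satisfies $\eta+\|H\|_{\dot H^{1/4}}+\|p(0,\cdot)\|_{\dot H^{-1/4}}\le\eps$. Then
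\[
\|\Delta p(0,\cdot)\|_{\dot H^{-1/4}}\les\|\Delta H\|_{\dot H^{1/4}} .
\]
If $H=\tilde H$, then $q=\tilde q$.
\end{proposition}

\begin{proof}
In Steps 1--4 all functions are evaluated at $x=0$, and $W=V$. Set
\[
D=\|\Delta H\|_{\dot H^{1/4}}+\|\Delta p\|_{\dot H^{-1/4}}+\sup_{k\in\Sigma_+,\,|k|\ge1}|k|^{1/2}|\Delta m(T,k)|\les\eps .
\]
Let $\gamma_N$ be the sum of the quantities $\gamma$ of Section~\ref{sec:unit} for $q^N$ and $\tilde q^N$. Put $e_1=\eps D+\|\Delta H\|_{\dot H^{1/4}}$ and $e_N=\gamma_ND+\|\Delta H^N\|_{Y^a}$ for $N\ge2$. By \eqref{env},
\begin{equation}\label{el2}
\|e\|_{\ell^2}\les\eps D+\|\Delta H\|_{\dot H^{1/4}} .
\end{equation}

\emph{Step 1. Three analytic functions.}
Let $|k|\le2N$ and rescale by $N$. On each unit time interval, $V-\operatorname{diag}(-2ik^2,2ik^2)$ is then $O(\eps)$ in $H^{-a}$, and likewise for $\tilde V$. So \eqref{R} can be solved there by a Neumann series in $H^{1-a}$. There are $O(N^2)$ such intervals. Hence $R(t,k)$ is entire in $k$, and $|R|\le Ce^{C|k|^2}$.

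Let $\zeta=k^2$. We consider the following functions of $t\in[0,T]$ and $\zeta$, on the indicated sets:
\begin{align*}
F_0&=\int_0^te^{-4i\zeta(t-t')}\Delta p(t')\,dt', &\mO_0&=\{|\zeta|\le4\}\cup\{-\tfrac{3\pi}4\le\arg\zeta\le-\tfrac\pi4\},\\
F_1&=R_{12}(t,k),\quad |\arg k|\le\tfrac{3\pi}8, &\mO_1&=\{|\zeta|\ge1,\ |\arg\zeta|\le\tfrac{3\pi}4\},\\
F_2&=\Delta m(t,k),\quad k\in\Sigma, &\mO_2&=\{|\zeta|\ge1,\ \tfrac\pi4\le\arg\zeta\le\tfrac{7\pi}4\}.
\end{align*}
They are analytic in $\zeta$. We claim that for $\zeta\in\mO_j\cap\mO_l$ with $N^2\le|\zeta|\le4N^2$,
\begin{equation}\label{jump}
N^{1/2}\|F_j-F_l\|_{L^\infty_t}+N^{1-\sigma}\|F_j-F_l\|_{\dot H^a_t}\les e_N .
\end{equation}
Each $F_j$ scales like $m$. So it suffices to show that $\|F_j-F_l\|_{A^a}\les e_N$ after rescaling by $N$.

\emph{Step 2. Proof of \eqref{jump} for $N=1$.}
Here $T\le1$ and $|k|\le2$. The equation for $R-I$ has the source $\Delta V=O(D)$ in $H^{-a}$, and its coefficients are $O(\eps)$ apart from the constant diagonal part. Hence $\|R-I\|_{A^0}\les D$. The off-diagonal entry then gives $\|R_{12}-F_0\|_{A^0}\les e_1$. For $k\in\Sigma$, integrating \eqref{rict} gives $\|m\|_{A^0}+\|\tilde m\|_{A^0}\les\eps$. The factorization of $R$ implies
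\[
\Delta m-R_{12}=(R_{11}-1)m-(R_{22}-1)\tilde m-R_{21}m\tilde m,
\]
which is $O(\eps D)$ in $A^0\subset A^a$.

\emph{Step 3. Proof of \eqref{jump} for $N\ge2$.}
Rescale by $N$, write $\gamma=\gamma_N$, and let $k\in\Sigma_\pm$ with $1\le|k|\le2$. Lemma~\ref{lem:m} applies to both solutions. We estimate $|H|^2m$ and $\bar Hm^2$ in $L^{4/3}$, and $\bar pm^2$ by the multiplier bound. This gives
\[
\|\mC\|_{\dot H^{-1/4}}\les\eps^3,\qquad \|\Delta\mC\|_{\dot H^{-1/4}}\les\eps^2(D+\|\Delta m\|_{A^{1/4}}).
\]
Take differences in \eqref{mK}. We have $\Delta m(0)=0$. The term with $\Delta m(T)$ is $O(D)$ if $k\in\Sigma_+$, and it vanishes on $[0,T)$ if $k\in\Sigma_-$. In both cases
\begin{equation}\label{dm}
\|\Delta m\|_{A^{1/4}}\les D .
\end{equation}
Next, $H\bar H_>$ is $O(\eps\gamma)$ in $L^{4/3}$ and $\|H_<\|_\mM\les\gamma$. So
\begin{equation}\label{coef}
\||H|^2\|_{\mN^a}+\|c\|_{\mN^a}+\|m\|_{A^a}\les\gamma,
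\end{equation}
and the same holds for $\tilde q$. From
\[
\Delta\mC=2ik\big(|H|^2\Delta m+\tilde m\Delta(|H|^2)\big)+\tilde m^2\Delta c+c(m+\tilde m)\Delta m
\]
we get $\|\Delta\mC\|_{\mN^a}\les\gamma D$. For $k\in\Sigma_-$ we have $F_2-F_0=K(2k\Delta H-\Delta\mC)$ on $[0,T]$, and this is $O(e_N)$ in $A^a$.

Now let $k\in\Sigma_+$. The function $r=m-H/(2ik)$ satisfies \eqref{mK} with $2kH$ replaced by $-\partial_tH/(2ik)$, and $K\partial_t$ maps $\dot H^{1/4}$ to $\dot H^{-1/4}$. Hence $\|r\|_{\dot H^{-1/4}}\les\eps$ and $\|\Delta r\|_{\dot H^{-1/4}}\les D$. Since
\[
\phi_t=2ik^2+2k^2\bar Hr+k\bar pm,
\]
Lemma~\ref{lem:mult}~iii) and \eqref{dm} give $\|\theta\|_\mM\les\eps D$. By \eqref{S}, on $[0,T]$,
\[
S=K_{-4ik^2}\Big(\Delta c+\big[ik(|H|^2+|\tilde H|^2)+cm+\tilde c\tilde m\big]S+\tilde c(e^{-\theta}-1)-c(e^\theta-1)\Big),
\]
because $\Re(-4ik^2)>0$ and $S(0)=0$. With \eqref{coef} this yields
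\[
\|S\|_{A^a}\les D,\qquad \big\|S-k\1_{[0,T]}K_{-4ik^2}\overline{\Delta p}\big\|_{A^a}\les e_N .
\]
By \eqref{sym}, the second bound says that $F_1-F_0=O(e_N)$ at the point $\bar k$. Finally, at the point $k$,
\[
F_1-F_2=\tilde m(e^\theta-1)-m(e^{-\theta}-1)-m\tilde mS,
\]
which is $O(\gamma D)$ in $A^a$. This covers all overlaps and proves \eqref{jump}.

\emph{Step 4. The Cauchy formula.}
We return to the original variables. By Step 3, $|R_{12}|\les|k|^{-1/2}$ for $k\in\Sigma_+\cup\overline{\Sigma_+}$, where the bar denotes complex conjugation. The remaining sector $|\arg k|\le\frac\pi8$ has opening $\frac\pi4$, and $R$ has order at most two. So the same bound holds there, by the Phragm\'en--Lindel\"of principle. Thus $F_1$ and $F_2$ tend to zero at infinity.

Choose a smooth partition of unity $\psi_0+\psi_1+\psi_2=1$ with $\psi_j$ supported in the interior of $\mO_j$, with $\psi_0$ supported in $|\zeta|<4$, and with $|\nabla\psi_j|\les|\zeta|^{-1}$. Put $F=\sum\psi_jF_j$. On $\mO_l$ we have $\bar\partial F=\sum_j(F_j-F_l)\bar\partial\psi_j$, and $\bar\partial F=0$ for $|\zeta|<1$. Since $F\to0$ at infinity,
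\[
F(t,\zeta)=\frac1\pi\iint\frac{\bar\partial F(t,\zeta')}{\zeta-\zeta'}\,dA(\zeta').
\]
For $|\zeta|\approx N^2$, the integral of $|\zeta'|^{-1}|\zeta-\zeta'|^{-1}$ over $|\zeta'|\approx N'^2$ is $O(\min(1,N'^2/N^2))$. By \eqref{jump} and Minkowski's inequality,
\begin{equation}\label{Fbound}
N^{1/2}\|F\|_{L^\infty_t}+N^{1-\sigma}\|F\|_{\dot H^a_t}\les\sum_{N'}\min(N/N',N'/N)^{1/2}e_{N'}=:\tilde e_N .
\end{equation}
Using \eqref{jump} once more, each $F_j$ obeys the same bound on $\mO_j$.

The bound for $F_2$ shows that the supremum in $D$ is $O(\|e\|_{\ell^2})$. At $\zeta=-iN^2$ we have $\Delta p=(\partial_t+4N^2)F_0+F_0(T)\delta_T$. So the bound for $F_0$ gives $N^{-1/2}\|\widehat{\Delta p}\|_{L^2(I_N)}\les\tilde e_N$; for $N=1$ we use only the $L^\infty$ part of \eqref{Fbound}. Summing squares and using \eqref{el2}, we get
\[
D\les\eps D+\|\Delta H\|_{\dot H^{1/4}} .
\]
This proves the Lipschitz estimate.

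\emph{Step 5. Recovery of the solution.}
If $H=\tilde H$, then $V=\tilde V$ at $x=0$, so $R=I$ and $m(0,t,k)=\tilde m(0,t,k)$ for all $t$ and $k\in\Sigma$. We finish with a Borg--Marchenko argument in the manner of \cite{Be}. Fix $t$ and use \eqref{R} in the variable $x$, with $W=U$. Now $R(x,\cdot)$ is entire of exponential type. By Lemma~\ref{lem:weyl}, $\phi-ikx=k\int_0^x\bar qm$ is bounded uniformly in $k\in\Sigma$, and so is $\theta$. Then \eqref{S} gives $S=O(|k|^{1/2})$ and $R_{12}=O(|k|^{-1/2})$ on $\Sigma$. By \eqref{sym}, the bound for $R_{12}$ also holds on the conjugate sector. The Phragm\'en--Lindel\"of principle and Liouville's theorem give $R_{12}\equiv0$. At $k=0$ this says that $\int_0^x(\tilde q-q)\,dy=0$ for every $x$.
\end{proof}

We can now prove uniqueness. Let $q,\tilde q\in\mZ^0_T$ be solutions with the same data. By continuity in time, it suffices to show that they agree on some interval $[0,T']$. Consider $q^N$ on the time interval $[0,1]$, and let $N\to\infty$. Then $B_\infty$ stays bounded and $\eta\to0$. Also $\sup_{x\le N}B(x)\to0$, because $\{q(x,\cdot):x\le1\}$ is compact in $H^{1/4}$ and multiplication by $\1_{[0,N^{-2}]}$ tends to zero strongly. By Lemma~\ref{lem:lax} and \eqref{pbound}, $q^N$ satisfies the hypotheses of Proposition~\ref{prop:apriori}~i) at $x=0$ for large $N$. Hence $\|p^N(0,\cdot)\|_{\dot H^{-1/4}}\to0$. The same is true for $\tilde q$, and Proposition~\ref{prop:lip} applies.

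\subsection{Existence and continuous dependence for $s<\frac12$}

\begin{proposition}\label{prop:exist}
Let $\delta$ be sufficiently small, and let $(G,H)\in\mD^s$ satisfy
\begin{equation}\label{hyp}
\|G\|_Y+\|\1_{[0,T]}H\|_{\dot H^{1/4}}+T^{1/2}(1+\|G\|_{L^2})<\delta .
\end{equation}
Then there is an admissible solution $q\in\mZ^s_T$. It satisfies \eqref{mass} and
\begin{equation}\label{concl}
\eta+B_\infty+\sup_x\|p(x,\cdot)\|_{\dot H^{-1/4}}\les\delta^{1/2}.
\end{equation}
The pair $(q,p)\in\mZ^s_T\times C_b([0,\infty);H^{\frac{2s-1}4})$ depends continuously on the data.
\end{proposition}

\begin{proof}
First let $q$ be regular, and assume that $\eta+B_\infty\le\eps$ on some subinterval $[0,T']$. Proposition~\ref{prop:apriori} gives
\begin{equation}\label{boot}
B_\infty+\sup_x\|p(x,\cdot)\|_{\dot H^{-1/4}}\les\|\1_{[0,T']}H\|_{\dot H^{1/4}}+\eta+T^{3/4}.
\end{equation}
By \eqref{mass}, the mass therefore changes by $O(\delta)$. For $f\in H^2_0(\R^+)$, the equation and $\|Q(x,\cdot)\|_{L^1_t}\les B_\infty^2\|q(x,\cdot)\|_{L^2_t}$ give
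\begin{equation}\label{weak}
|\la q(t)-q(t'),f\ra|\les|t-t'|^{1/2}\|f'\|_{H^1}\sup_t\|q(t)\|_{L^2}.
\end{equation}
Take $f=G*\varphi$, with $\varphi$ as in Lemma~\ref{lem:lax}. Then $\|G-f\|_{L^2}+\|f'\|_{H^1}\les\|G\|_Y$. Let $X=\sup_t\|q(t)-G\|_{L^2}$. From
\[
\|q(t)-G\|_{L^2}^2=\|q(t)\|_{L^2}^2-\|G\|_{L^2}^2-2\Re\la q(t)-G,G\ra
\]
we obtain $X^2\les\delta+\delta X$. Hence $\eta\les\delta^{1/2}$, and \eqref{concl} follows from \eqref{boot}. For $\delta\ll\eps^2$ this improves the assumption. By continuity and Lemma~\ref{lem:H1}, the regular solution exists on $[0,T]$ and satisfies \eqref{concl}.

For general data, choose $G_n\in C_c^\infty(\R^+)$ and $H_n\in C_c^\infty(0,T)$ converging to $G$ and $H|_{[0,T]}$ in the norms of $\mD^s$. Let $q_n$ be the regular solutions. The corresponding sequences $N^sd_N^*$ are precompact in $\ell^2$. So by Proposition~\ref{prop:apriori}~ii), the high frequency tails of $q_n(\cdot,t)$ in $H^s$, of $q_n(x,\cdot)$ in $H^{\frac{2s+1}4}$, and of $p_n(x,\cdot)$ in $H^{\frac{2s-1}4}$ are small uniformly in $n$, $t$ and $x$.

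The $q_n$ are also tight. For each $n$ and $L$ there is $x\in[L,2L]$ with $\|q_n(x,\cdot)\|_{L^2}^2\les L^{-1}$. By the tail bound, $\|q_n(x,\cdot)\|_{\dot H^{1/4}}=o(1)$ at this point as $L\to\infty$, uniformly in $n$. Then \eqref{mass} shows that $\int_{2L}^\infty|q_n(y,t)|^2dy=o(1)$.

With \eqref{weak} and the Arzel\`a--Ascoli theorem, a subsequence converges in $C_tL^2_x$, and hence in $C_tH^s_x$. For fixed $L$, the functions $x\mapsto\hat q_n(x,\cdot)\in L^2(|\tau|\le L)$ are uniformly Lipschitz by \eqref{ft}, and they converge in $L^2_x$. So they converge uniformly in $x$. By the tail bounds and \eqref{ptrace}, $(q_n,p_n)$ converges in the space in the statement. The limit is a solution satisfying \eqref{mass} and \eqref{concl}, and it is admissible by Lemma~\ref{lem:lax}.

By uniqueness, the whole sequence converges, for every choice of the approximations. A diagonal argument gives continuous dependence.
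\end{proof}

Any data can be rescaled to satisfy \eqref{hyp}, which is an open condition. The scaling factor and $T$ are uniform on compact subsets of $\mD^0$. For $s>0$ they are also uniform on bounded subsets of $\mD^s$, since $\|G^N\|_Y\les N^{-\min(s,\nu)}\|G\|_{H^s}$ and, by interpolation with $L^2$, $\|\1_{[0,T]}H\|_{\dot H^{1/4}}\les T^{0+}\|H\|_{H^{\frac{2s+1}4}}$. This proves Theorem~\ref{thm:local} for $\alpha=0$ and $s<\frac12$. Uniformity on compact subsets of $\mD^0$ also shows that a solution with data in $\mD^s$ remains in $\mZ^s$ for as long as it exists in $\mZ^0$.

\subsection{The case $s=\frac12$}\label{sec:half}
At this exponent we can use the linear theory of \cite{EGT}. We need an endpoint version of their trilinear estimate, cf.\ also \cite{Ta}. Let $\|u\|_{X^{r,b}}=\|\la\xi\ra^r\la\tau+\xi^2\ra^b\hat u\|_{L^2}$, and fix $b=\frac12-\frac1{64}$.

\begin{lemma}\label{lem:tri}
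The maps $u_1\overline{\partial_xu_2}u_3$ and $u_1\bar u_2u_3\bar u_4u_5$ are bounded from products of $X^{1/2,b}$ to $X^{1/2,-b}$.
\end{lemma}

\begin{proof}
We use $X^{0,b}\subset L^4$, $X^{1/2,b}\subset L^8$, and the smoothing and maximal function estimates $X^{-\frac12,\frac12+}\subset L^\infty_xL^2_t$, $X^{\frac14,\frac12+}\subset L^4_xL^\infty_t$; see \cite[Section 3.2]{EGT}. For the quintic term, put the dual function and the factor of highest frequency in $L^4$, and the others in $L^8$.

For the cubic term, duality leads to a form with $\xi_0+\xi_2=\xi_1+\xi_3$ and the multiplier
\[
\Big(\frac{\la\xi_0\ra\la\xi_2\ra}{\la\xi_1\ra\la\xi_3\ra}\Big)^{1/2}\prod_{j=0}^3L_j^{-b},\qquad L_j=\la\tau_j+\xi_j^2\ra .
\]
Since $\xi_0^2+\xi_2^2-\xi_1^2-\xi_3^2=2(\xi_1\xi_3-\xi_0\xi_2)$, we have $\la\xi_0\ra\la\xi_2\ra\les\la\xi_1\ra\la\xi_3\ra+\max L_j$. If $\la\xi_0\ra\la\xi_2\ra\les\la\xi_1\ra\la\xi_3\ra$, use $L^4$ four times. Otherwise $L_i=\max L_j\gtrsim\la\xi_0\ra\la\xi_2\ra$. With $\lambda=\max\la\xi_j\ra$, the multiplier is then at most a constant times
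\[
\lambda^{14/64}\la\xi_1\ra^{-1/2}\la\xi_3\ra^{-1/2}\prod_{j\ne i}L_j^{-\frac12-\frac1{64}} .
\]
Put the factor $i$ in $L^2$. One of the other three has frequency comparable to $\lambda$. Put it in $L^\infty_xL^2_t$, which gains $\lambda^{-1/2}$, and put the last two in $L^4_xL^\infty_t$. These three indices include $1$ or $3$, so the maximal estimates cost at most $\lambda^{1/4}\la\xi_1\ra^{1/2}\la\xi_3\ra^{1/2}$. The total power of $\lambda$ is negative.
\end{proof}

Let $g_e$ be the even extension of $g$, and let $h_g(t)=(e^{it\partial_x^2}g_e)(0)$, multiplied by a smooth cutoff equal to one on $[-1,1]$. We claim that
\[
\int_0^1|h_g(x^2)-g(x)|^2\frac{dx}x\les\|g\|_{H^{1/2}}^2 ;
\]
compare \cite{Au}. For $x\approx N^{-1}$, split $g_e$ at $|\xi|=N$. The low frequency contributions differ by $O(N^{-1}\int_{|\xi|\le N}|\xi\hat g_e|)$. The high frequencies contribute to the integral at most $N\|P_{>N}g_e\|_{L^2}^2$ and, by Kato smoothing, $N^2\|P_{>N}g_e\|^2_{\dot H^{-1/2}}$. Summing in $N$ proves the claim. By Hardy's inequality, the norm of $\mD^{1/2}$ is therefore equivalent to $\|g\|_{H^{1/2}}+\|\1_{\R^+}(h-h_g)\|_{H^{1/2}(\R)}$. In particular, regular data are dense in $\mD^{1/2}$.

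Let $X_T$ be the restriction of $X^{1/2,b}$ to $\R^+\times[0,T]$, $T\leq1$. The solution of $iu_t+u_{xx}=f$ with data $(g,h)$ satisfies
\begin{equation}\label{linear}
\|u\|_{X_T}+\|u\|_{\mZ^{1/2}_T}\les\|(g,h)\|_{\mD^{1/2}}+T^{0+}\|f\|_{X^{1/2,-b}} .
\end{equation}
This follows from the formula for $u$ in \cite[Section 2]{EGT} and from \cite[Lemmas 3.1, 3.2 and Propositions 3.3, 3.4]{EGT}, all of which include $s=\frac12$. They bound the free evolution, the Duhamel term and their traces, and they bound the boundary operator by the $H^{1/2}(\R)$ norm of its datum extended by zero. The trace of the Duhamel term is such a datum, because we may take $f$ supported in $[0,T]$.

Now let regular data $(G_n,H_n)$ converge in $\mD^{1/2}$. By Proposition~\ref{prop:exist} with $s=\frac14$, the regular solutions $q_n$ exist on a common interval $[0,T_0]$, and $(q_n,p_n)$ converges. We have $H^{1/4}\subset L^4$, $H^{3/8}\subset L^8$ and $H^{3/8}\cdot H^{-1/8}\subset H^{-1/4}$. So by \eqref{mass}, the phases $\Theta_n$ converge in
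\begin{equation}\label{phase}
C_t(L^\infty_x\cap\dot H^1_x)\cap C_b([0,\infty);H^{3/4}_t).
\end{equation}
For $\Theta$ in this space, multiplication by $e^{\pm i\Theta}$ is bounded on $\mZ^{1/2}_{T_0}$ and depends continuously on $\Theta$. The same is true on the data space, since $|\Theta(x,0)-\Theta(0,x^2)|\les x^{1/2}$.

The functions $u_n=e^{i\Theta_n}q_n$ solve $iu_t+u_{xx}+iu^2\bar u_x+\frac12|u|^4u=0$, and their data converge in $\mD^{1/2}$. They are the $H^1$ solutions constructed in \cite{EGT}, so they belong to $X_{T_0}$. As $b<\frac12$, the norm $\|u_n\|_{X_T}$ is continuous in $T$ and tends to zero with $T$. By \eqref{linear}, Lemma~\ref{lem:tri} and continuity, $u_n$ is bounded in $X_T$ for some $T$ depending only on the norm of the data. The same estimates for differences show that $u_n$ is Cauchy in $\mZ^{1/2}_T$. Hence so is $q_n$. This gives existence, and continuous dependence follows by a diagonal argument.

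\subsection{The proof of Theorem~\ref{thm:local} for general $\alpha$}\label{sec:alpha}
Put $G=\mG_{-\alpha}g$. As in \cite{EGT}, we must find $H$ with $H=e^{i\alpha M_H}h$, where $M_H(t)=\Theta(0,t)$ is the mass of the solution of \eqref{DNLS}.

Let $s<\frac12$. Since $\mM$ contains the functions of bounded variation, $g\mapsto G$ is continuous on $H^s$ and maps bounded sets to bounded sets. Rescale so that $(G,h)$ satisfies \eqref{hyp} with a very small $\delta$. On the ball $\|H\|_{\dot H^{1/4}}\le C_0\delta$ of functions on $[0,T]$, \eqref{mass} and Propositions~\ref{prop:exist} and~\ref{prop:lip} give
\[
\|M_H-M_H(0)\|_\mM\les\delta,\qquad \|M_H-M_{\tilde H}\|_\mM\les\|H-\tilde H\|_{\dot H^{1/4}} .
\]
So $H\mapsto e^{i\alpha M_H}h$ is a contraction of this ball, for a suitable $C_0$ and for $\delta$ small in terms of $\alpha$. Its fixed point is continuous in $(g,h)$. Since $e^{i\alpha M_H}\in\mM$, it lies in $H^{\frac{2s+1}4}$ and is continuous in that norm as well.

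By \eqref{mass} and Proposition~\ref{prop:exist}, $\Theta$ depends continuously on the data in $C_t\mM_x\cap C_b([0,\infty);\mM_t)$. Hence $u=e^{-i\alpha\Theta}q\in\mZ^s_T$ is a solution which depends continuously on $(g,h)$. Conversely, let $\mG_\alpha q$ be any solution. On a short time interval, $q(0,\cdot)$ lies in the ball and is a fixed point. This proves uniqueness.

For $s=\frac12$, apply the above with $s=\frac14$. Then $\Theta$ depends continuously on the data in the space \eqref{phase}. So $(G,H)$ depends continuously on $(g,h)$ in $\mD^{1/2}$, and Section~\ref{sec:half} applies. \qed

\section{Global wellposedness}\label{sec:global}

We now prove Theorem~\ref{thm:global}. By the remark after Proposition~\ref{prop:exist} and by Lemma~\ref{lem:H1}, it suffices to treat $s=0$.

For i), fix $T$ and rescale so that $T$ becomes very small. This does not change $\|G\|_{L^2}$ or $\|H\|_{\dot H^{1/4}}$, and $\|G\|_Y\les\|G\|_{L^2}$. So \eqref{hyp} holds, and the solution exists up to time $T$.

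For ii), we work at $k=i$. Fix $M_0<2\pi$. From now on $\eps$ and the constants may depend on $M_0$. For $q\in L^2(\R^+)$ with $\|q\|_Y\le\eps$, define
\[
\mathcal I(q)=\tfrac12\|q\|_{L^2}^2-\Im\Lambda(0,i)+\tfrac12|m(0,i)|^2 .
\]

\begin{lemma}\label{lem:coer}
If $\|q\|_{L^2}^2\le M_0$, then $\frac12|m(0,i)|^2\le\mathcal I\les\|q\|_Y^2$ and $\|q\|_Y\les\mathcal I^{\nu/2}$.
\end{lemma}

\begin{proof}
The upper bound follows from \eqref{expand}, since the quadratic part of $\frac12\|q\|_{L^2}^2-\Im\Lambda$ is $\frac1{4\pi}\int\frac{\xi^2}{\xi^2+4}|\hat q|^2$. Put $w=q+2m-i|m|^2m$ on $\R$. From \eqref{ricx} one checks that
\begin{gather*}
\tfrac12|q|^2+\Re(\bar qm)=\tfrac12|w|^2-\tfrac12|m|^6-\tfrac12\partial_x|m|^2,\\
m_x=w-i\bar wm^2+3i|m|^2m-|m|^4m .
\end{gather*}
The first identity gives $2\mathcal I=\|w\|_{L^2}^2-\|m\|_{L^6}^6+|m(0)|^2$. The second gives $|\partial_x|m||\le(1+|m|^2)|w|+|m|^5$. Also $\|m\|_{L^2}\le\frac12(1+C\eps^2)\|q\|_{L^2}$, because $K_{-2}$ has norm $\frac12$ on $L^2$.

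Apply the sharp inequality $\|f\|_{L^6}^6\le\frac4{\pi^2}\|f\|_{L^2}^4\|f'\|_{L^2}^2$ of \cite{We} to $f=|m|$. We get
\[
\|m\|_{L^6}^3\le\Big(\frac{M_0}{2\pi}+C\eps^2\Big)\|w\|_{L^2}.
\]
Hence $2\mathcal I\ge|m(0)|^2$ and $\|w\|_{L^2}+\|m\|_{L^6}^3+\|m_x\|_{L^2}\les\mathcal I^{1/2}$. Finally,
\[
\|q\|_Y\les\|w\|_{L^2}+\|m\|_{L^6}^3+\|m\|_{L^2}^{1-\nu}\|m_x\|_{L^2}^\nu\les\mathcal I^{\nu/2}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:almost}
Let $q$ be a regular solution on $[0,T]$, with $T$ arbitrary. If $H=0$, $\|G\|_{L^2}^2\le M_0$ and $\eta\le\eps$, then $\sup_t\mathcal I(q(t))\le2\mathcal I(G)$.
\end{lemma}

\begin{proof}
All functions are evaluated at $x=0$. Proposition~\ref{prop:apriori}~i) and a continuity argument in $T$ give $\|p\|_{H^{-1/4}}\les\eps$.

We first show that $\|m(\cdot,i)\|_{H^a}\les\eps$. Formula \eqref{mK} degenerates at $k=i$, so we use analyticity. Let $|k-i|\le\frac14$. On each unit time interval, integrating \eqref{rict} and \eqref{flux} gives $\|m\|_\mM\les\eps$ and $\|\Lambda\|_\mM\les1$. The squares of the $H^{\pm a}$ norms are comparable to the sums of the squares of their localizations to unit intervals. Hence $e^{\pm\Lambda}$ are multipliers on $H^{\pm a}$, uniformly in $T$. The function $\psi=me^\Lambda$ satisfies $\psi_t+4ik^2\psi=pe^\Lambda$, and its values at $t=0,T$ are $O(\eps)$. Therefore
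\[
\|\psi(\cdot,k)\|_{H^a}\les\eps/|\Re k| .
\]
On the circle $|k-i|=\frac14$ we have $|(k-i)^2+\frac1{16}|=\frac12|\Re k|$. The maximum principle for the analytic $H^a$-valued function $((k-i)^2+\frac1{16})\psi$ gives $\|\psi(\cdot,i)\|_{H^a}\les\eps$, as needed.

The mass is conserved. At $k=i$, equations \eqref{rict} and \eqref{flux} give $\partial_t\mathcal I=|m|^2\Im(\bar pm)$. Hence
\[
|\mathcal I(q(t))-\mathcal I(G)|\les\|p\|_{H^{-a}}\|m\|_{H^a}\|m\|_{L^\infty}^2\les\eps^2\sup_t\mathcal I(q(t)),
\]
where the last step uses Lemma~\ref{lem:coer}.
\end{proof}

Let $\|G\|_{L^2}^2<M_0<2\pi$, and approximate $G$ in $L^2$ by $G_n\in C_c^\infty(\R^+)$. After one rescaling, all the norms $\|G_n\|_Y$ are as small as we like. By Lemmas~\ref{lem:coer}, \ref{lem:almost} and~\ref{lem:H1} and continuity, the regular solutions $q_n$ are global, and $\|q_n(t)\|_Y\les\|G_n\|_Y^\nu$ for all $t$. So \eqref{hyp} holds at every starting time with one value of $T$, and with room to spare. Applying Proposition~\ref{prop:exist} on consecutive intervals, we conclude that $q_n$ converges to a global solution with data $G$. \qed

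\section{Appendix}

The following facts are of a standard kind, and we include short proofs.

\begin{lemma}\label{lem:mult}
Let $|r|<\frac12$.\\
i) $\|fg\|_\mM\le\|f\|_{L^\infty}\|g\|_\mM+\|f\|_\mM\|g\|_{L^\infty}$. The space $\mM$ contains $BV$ and $\dot H^r\cap\dot H^{1-r}$, and $A^0\subset H^r$.\\
ii) $\|fu\|_{\dot H^r}\les\|f\|_\mM\|u\|_{\dot H^r}$.\\
iii) $\|\int_{-\infty}^tfg\|_\mM\les\|f\|_{\dot H^r}\|g\|_{\dot H^{-r}}$.\\
iv) Let $|\Re z|\approx|z|\approx1$ and $0\leq r<\frac12$. Then $K_z$ maps $\mN^r$ to $A^r$, $H^{-r}$ to $A^0$, and finite measures to $A^r\cap\dot H^{-r}$.
\end{lemma}

\begin{proof}
Part i) is immediate from the definition and from the resulting Littlewood--Paley bound $\|P_jf\|_{L^2}\les2^{-j/2}\|f\|_\mM$, $j\in\mathbb Z$.

For ii), we may assume $r>0$ by duality. Write $fu=\sum_j(P_{\le j}f\,P_ju+P_jf\,P_{<j}u)$. The $j$th term has frequencies $O(2^j)$, and its $L^2$ norm is at most a constant times
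\[
\|f\|_\mM\Big(\|P_ju\|_{L^2}+\sum_{l<j}2^{(l-j)/2}\|P_lu\|_{L^2}\Big).
\]
Since $0<r<\frac12$, we can sum in $\dot H^r$.

For iii), let $\Phi$ be the primitive. The $L^\infty$ bound follows from ii), applied to the indicator of a half line. For $\varphi\in L^2$,
\[
\int(\Phi(t+y)-\Phi(t))\varphi(t)\,dt=\int fg\,(\varphi*\1_{[0,y]}).
\]
The norm of $\varphi*\1_{[0,y]}$ in $L^\infty\cap\dot H^{1/2}\subset\mM$ is $O(y^{1/2}\|\varphi\|_{L^2})$, so ii) applies again.

For iv), the symbol of $K_z$ is $O(\la\tau\ra^{-1})$. So $K_z$ maps $\mN^r$ to $\dot H^r\cap\dot H^{1-r}$ and $H^{-r}$ to $H^{1-r}$. It maps measures to $L^1\cap BV$. Now use i) and Sobolev embedding.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Au} C. Audiard, \emph{Global Strichartz estimates for the Schr\"odinger equation with non zero boundary conditions and applications}, arXiv:1702.06792.
\bibitem{BP} H. Bahouri and G. Perelman, \emph{Global well-posedness for the derivative nonlinear Schr\"odinger equation}, Invent. Math. 229 (2022).
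\bibitem{Be} C. Bennewitz, \emph{A proof of the local Borg--Marchenko theorem}, Comm. Math. Phys. 218 (2001).
\bibitem{BL} H. A. Biagioni and F. Linares, \emph{Ill-posedness for the derivative Schr\"odinger and generalized Benjamin--Ono equations}, Trans. Amer. Math. Soc. 353 (2001).
\bibitem{EGT} M. B. Erdo\u gan, T. B. G\"urel and N. Tzirakis, \emph{The derivative nonlinear Schr\"odinger equation on the half line}, Ann. Inst. H. Poincar\'e C 35 (2018), 1947--1973. Numbering as in arXiv:1706.06898.
\bibitem{F} A. S. Fokas, \emph{A unified transform method for solving linear and certain nonlinear PDEs}, Proc. Roy. Soc. London A 453 (1997).
\bibitem{HKNV} B. Harrop-Griffiths, R. Killip, M. Ntekoume and M. Vi\c san, \emph{Global well-posedness for the derivative nonlinear Schr\"odinger equation in $L^2(\R)$}, arXiv:2204.12548.
\bibitem{KN} D. J. Kaup and A. C. Newell, \emph{An exact solution for a derivative nonlinear Schr\"odinger equation}, J. Math. Phys. 19 (1978).
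\bibitem{KNV} R. Killip, M. Ntekoume and M. Vi\c san, \emph{On the well-posedness problem for the derivative nonlinear Schr\"odinger equation}, Anal. PDE 16 (2023), 1245--1270.
\bibitem{KVZ} R. Killip, M. Vi\c san and X. Zhang, \emph{Low regularity conservation laws for integrable PDE}, Geom. Funct. Anal. 28 (2018).
\bibitem{KS} F. Klaus and R. Schippa, \emph{A priori estimates for the derivative nonlinear Schr\"odinger equation}, Funkcial. Ekvac. 65 (2022).
\bibitem{L1} J. Lenells, \emph{The derivative nonlinear Schr\"odinger equation on the half-line}, arXiv:0808.1534.
\bibitem{L2} J. Lenells, \emph{The solution of the global relation for the derivative nonlinear Schr\"odinger equation on the half-line}, arXiv:1008.5379.
\bibitem{Sa} A. L. Sakhnovich, \emph{Initial value problems for integrable systems on a semi-strip}, SIGMA 12 (2016), 001.
\bibitem{Ta} H. Takaoka, \emph{Well-posedness for the one-dimensional nonlinear Schr\"odinger equation with the derivative nonlinearity}, Adv. Differential Equations 4 (1999).
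\bibitem{TX} X. Tang and G. Xu, \emph{Microscopic conservation laws for the derivative nonlinear Schr\"odinger equation}, Lett. Math. Phys. 111 (2021).
\bibitem{Tao} T. Tao, \emph{Global regularity of wave maps II. Small energy in two dimensions}, Comm. Math. Phys. 224 (2001).
\bibitem{We} M. I. Weinstein, \emph{Nonlinear Schr\"odinger equations and sharp interpolation estimates}, Comm. Math. Phys. 87 (1983).
\bibitem{Wu} Y. Wu, \emph{Global well-posedness for the nonlinear Schr\"odinger equation with derivative in energy space}, Anal. PDE 6 (2013), 1989--2002.
\end{thebibliography}

\end{document}
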